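\documentclass[12pt,a4paper,twoside]{article}
\usepackage{a4wide,amsmath,amsfonts,amssymb,amsthm,mathrsfs}

\newcommand\Z{{\mathbb Z}}
\newcommand\Q{{\mathbb Q}}
\newcommand\Cp{{\mathbb C}_p}
\newcommand\bC{{\mathbf C}}
\newcommand\cM{{\mathcal M}}
\newcommand\ccM{\overline{\mathcal M}}
\newcommand\cC{{\mathscr C}}
\newcommand\cG{{\mathscr G}}
\newcommand\cH{{\mathscr H}}
\newcommand\cO{{\mathcal O}}
\newcommand\GG{\Gamma}
\newcommand\hGG{\hat{\Gamma}}
\newcommand\ld{\lambda}
\newcommand\sg{\sigma}
\newcommand\om{\omega}
\newcommand\ra{\rightarrow}
\newcommand\ssm{\smallsetminus}
\newcommand\ol{\overline}
\newcommand\an{\mathrm{an}}
\newcommand\out{\mathrm{Out}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
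\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Moduli spaces of curves over $p$-adic fields\\ and the congruence subgroup problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\cM_{g,n}$ be the moduli stack of smooth curves of a fixed hyperbolic type $(g,n)$.
The congruence subgroup problem asks whether every finite \'etale covering of $\cM_{g,n}$ becomes
trivial over some geometric level structure. It is open for $g\geq 3$. We prove, for all $g$, $n$
and all primes $p$, that the answer is positive {\it locally on the $p$-adic analytic moduli space}.

In \S 2 and \S 3, we study the zeros of the differentials attached to $\Z_p(1)$-torsors on a curve.
In \S 4, they are used to show that the outer Galois representation of a hyperbolic curve, over any
field algebraic over its field of moduli, is faithful on every $p$-adic decomposition group. This
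also reproves resolution of nonsingularities and extends it to base fields with transcendental
residue field.

In \S 5, we treat the D--M boundary. In \S 6, we conclude that every level structure becomes a
topological covering of Berkovich spaces over a suitable geometric level structure. Hence the
congruence kernel of the mapping class group is the profinite fundamental group of the tower of
these spaces, for any one prime $p$. We do not decide whether this group is trivial.
\end{abstract}

\section{Level structures and their $p$-adic nerves}\label{levels}

Our notation is essentially that of Boggi \cite{B}. Fix $g$ and $n$ with $2g-2+n>0$. We write $\Pi$
for the fundamental group of a surface of genus $g$ with $n$ punctures and $\GG$ for its pure mapping
class group. A hat denotes profinite completion. The moduli stack $\cM_{g,n}$ and its
Deligne--Mumford (D--M) compactification $\ccM_{g,n}$ are considered over $\ol{\Q}$, so that the
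\'etale fundamental group of $\cM_{g,n}$ is $\hGG$. The absolute Galois group of a field $F$ is
denoted by $G_F$.

A {\it level} is a normal subgroup $\GG^\ld$ of finite index in $\GG$. It defines a Galois covering
$\cM^\ld\ra\cM_{g,n}$, the associated {\it level structure}. The normalization of $\ccM_{g,n}$ in
$\cM^\ld$ is denoted by $\ccM^\ld$. A characteristic subgroup $K$ of finite index in $\Pi$ gives the
{\it geometric level} $\GG^K:=\ker(\GG\ra\out(\Pi/K))$. The {\it congruence kernel} is
$$\cC:=\ker(\hGG\ra\out(\hat\Pi))=\bigcap_K\hGG^K,$$
and the {\it congruence subgroup property} is the assertion that $\cC=\{1\}$.

We use three properties of level structures.
\begin{itemize}
\item[(L1)] There are levels $\GG^\mu$, among the Looijenga levels, which contain a geometric level
and for which $\ccM^\mu$ is a smooth projective variety with normal crossing boundary. Every
geometric level contains one of them (\cite{B}, Corollary~2.3, Proposition~3.2, Theorem~3.11 and
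Proposition~3.12).

\item[(L2)] The inertia group in $\hGG$ of a point of $\varprojlim_\ld\ccM^\ld$, relative to such a
$\ccM^\mu$, is contained in a conjugate of the closed subgroup generated by the Dehn twists about a
system of disjoint simple closed curves. This subgroup meets $\cC$ trivially. Indeed, by
Proposition~3.12 of \cite{B}, for every $m\geq 2$ there is a Looijenga level such that a product of
powers of these twists belongs to it only if all exponents are divisible by $m$.

\item[(L3)] Let $P=\cM_{g_1,n_1}\times\dots\times\cM_{g_s,n_s}\ra\ccM_{g,n}$ be the clutching map of
a stratum. Every irreducible component of $P\times_{\ccM_{g,n}}\ccM^\ld$, with its reduced structure,
is finite \'etale over $P$ (\cite{B}, \S 4).
\end{itemize}
We fix one level $\GG^\mu$ as in (L1). It is enough to consider levels contained in $\GG^\mu$, and we
do so from now on. Thus all the $\ccM^\ld$ are normal projective varieties.

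Fix also a prime $p$ and an embedding $\ol\Q\subset\Cp$. For a variety $Y$ over a complete
non-archimedean field, let $Y^\an$ be its Berkovich space \cite{Ber1}. A point $v$ of $Y^\an$ is a
point of the scheme $Y$ together with an absolute value on its residue field which extends that of
the base field. The completed residue field is denoted by $\cH(v)$.

\begin{definition}
The {\it $p$-adic nerve} $N_p^\ld$ of a level structure is the topological space underlying
$(\ccM^\ld\otimes\Cp)^\an$.
\end{definition}

This space is compact, Hausdorff and path connected \cite{Ber1}. It is locally contractible and has
the homotopy type of a finite simplicial complex (\cite{HL}, Ch.~14). If $\ccM^\ld$ has a strictly
semistable model at $p$, then $N_p^\ld$ is homotopy equivalent to the nerve of the special fiber
\cite{Ber3}, whence the name.

A finite morphism $Y\ra X$ is {\it locally trivial} if every point of $X^\an$ has an open neighborhood
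over which $Y^\an$ is a disjoint union of isomorphic copies of that neighborhood. This is much
stronger than being \'etale. For instance, if $X$ is projective with good reduction, then $X^\an$ is
contractible \cite{Ber3}, and every locally trivial covering of $X$ is trivial.

\begin{remark}\label{quotient}
Let a finite group $Q$ act on a projective variety $Y$. The space underlying $(Y/Q)^\an$ is the
topological quotient $Y^\an/Q$. If $Q$ acts freely on $Y^\an$, every point has an open neighborhood
whose translates are pairwise disjoint, so that $Y\ra Y/Q$ is locally trivial.
\end{remark}

The main result, Theorem~\ref{main}, says that every level structure becomes locally trivial over
some geometric level structure. It gives an isomorphism
$\cC\cong\varprojlim_K\hat\pi_1(N^K_p)$ (Theorem~\ref{kernel}). Both are deduced from
Theorem~\ref{descent}, which concerns a single curve.

\section{Kummer coverings of the disc}\label{kummer}

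From now on, $\bC$ denotes a complete, algebraically closed, non-archimedean extension of $\Q_p$,
with no restriction on its residue field or on its group of real absolute values. A {\it closed disc}
is an affinoid space $D$ with $\cO(D)\cong\bC\langle t\rangle$. We put $\|h\,dt\|:=\sup_D|h|$. This
norm on $\Omega^1(D)$ does not depend on the coordinate. A unit $u$ on $D$ has constant absolute
value, and so $\|du/u\|\leq 1$.

Line bundles on $D$ are trivial. Therefore a class $\xi$ in
$H^1(D,\Z_p(1)):=\varprojlim_j H^1(D,\mu_{p^j})$ is given by a tower of torsors
$$T_j\colon\ y_j^{p^j}=u_j,\qquad u_0=1,\qquad u_{j+1}=u_jv_j^{p^j},$$
where $u_j$ and $v_j$ are units on $D$, and $T_{j+1}\ra T_j$ is given by $y_{j+1}^p=y_jv_j$. Define
$$\om_\xi:=\lim_{j\to\infty}\frac{du_j}{u_j}=\sum_{i\geq 0}p^i\,\frac{dv_i}{v_i}\in\Omega^1(D).$$
This form depends only on $\xi$. It is $\Z_p$-linear in $\xi$ and compatible with maps of discs.
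For the Kummer class of a unit $u$, it equals $du/u$. If $X$ is a smooth curve over $\bC$ and
$\xi\in H^1(X,\Z_p(1))$, we obtain compatible forms $\om_\xi$ on all closed discs in $X^\an$.

Lepage \cite{Lep} observed that a zero of $\om_\xi$ of order $e-1$, where $e$ is not a power of $p$,
produces points of positive genus on the torsors $T_j$. We cannot control the orders of the zeros
which will occur. The following variant has a weaker conclusion, but applies to all zeros.

\begin{lemma}\label{disc}
Let $D$ be a closed disc and $\xi\in H^1(D,\Z_p(1))$. Suppose that $\om_\xi\neq 0$ and that $\om_\xi$
has a zero in $D$. Then some connected component of some $T_j$ is not a closed disc.
\end{lemma}

\begin{proof}
Assume the contrary, and choose components $D_j\subset T_j$ such that $D_{j+1}$ maps onto $D_j$.
On the disc $D_j$, consider the form
$$\om_j:=p^{-j}\om_\xi=\frac{dy_j}{y_j}+\sum_{i\geq 0}p^i\,\frac{dv_{j+i}}{v_{j+i}}.$$
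It is non-zero and has a zero. Putting $u:=y_jv_j$, we have, for the norm of $\Omega^1(D_j)$,
\begin{equation}\label{bounds}
\|\om_j\|\leq 1,\qquad\|\om_j-du/u\|\leq|p|.
\end{equation}
Write the \'etale map $D_{j+1}\ra D_j$ in coordinates as $t=\phi(s)$. The unit $\phi'$ has a constant
absolute value $\delta$, and $\phi^*\om_j=p\,\om_{j+1}$ gives
$\|\om_{j+1}\|=\delta|p|^{-1}\|\om_j\|$. We claim that $\delta\geq|p|^{1/2}$. This implies
$\|\om_j\|\geq|p|^{-j/2}\|\om_0\|$ for all $j$, which contradicts (\ref{bounds}).

If $\phi$ is an isomorphism, then $\delta=1$. Otherwise $D_{j+1}$ is the whole torsor $y^p=u$. Let
$\tau$ generate its Galois group, so that $y\circ\tau=\zeta y$ for a primitive $p$-th root of unity
$\zeta$. Put $\epsilon:=|\zeta-1|=|p|^{1/(p-1)}$.

Let $a\in D_{j+1}(\bC)$. Automorphisms of a closed disc are isometries, and each $\tau^i$ with
$0<i<p$ generates the Galois group. Hence the numbers $|\tau^ia-a|$, for $0<i<p$, have a common
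value $\rho\leq 1$. The function $\phi(s)-\phi(a)$ has norm $1$, since $\phi$ is surjective. By
Weierstrass preparation, it is the product of $\prod_{i=0}^{p-1}(s-\tau^ia)$ and a unit of absolute
value $1$. Thus $\delta=\rho^{p-1}$.

Suppose that $\delta<|p|^{1/2}$, that is, $\rho^2<\epsilon$. Since $y$ has constant absolute value,
its Taylor expansion at $a$ gives
$$\Bigl|(\zeta-1)-\frac{y'(a)}{y(a)}(\tau a-a)\Bigr|\leq\rho^2<\epsilon.$$
Hence $|y'(a)/y(a)|=\epsilon/\rho$. From $\phi^*(du/u)=p\,dy/y$ we then get
$$\Bigl|\frac{u'}{u}(\phi(a))\Bigr|=\frac{|p|\,\epsilon}{\rho^p}\geq\frac{|p|\,\epsilon}{\rho^2}>|p|.$$
This holds for every $a$. By (\ref{bounds}), the form $\om_j$ has no zero, a contradiction.
\end{proof}

We also need the following known form of the Hodge--Tate decomposition. It goes back to Tate
\cite{Tate} and Coleman \cite{Col}. For an arbitrary field $\bC$ it is contained in the work of Scholze.

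\begin{theorem}\label{HT}
Let $X$ be a smooth proper connected curve over $\bC$. The forms $\om_\xi$, for
$\xi\in H^1(X,\Z_p(1))$, are regular differentials on $X$, and they span $H^0(X,\Omega^1)$ over $\bC$.
\end{theorem}

\begin{proof}
For a smooth rigid space $Y$, Proposition~3.23 and Lemma~3.24 of \cite{S2} give a functorial
$\Z_p$-linear map
$$\mathrm{HT}\colon H^1(Y,\Z_p(1))\ra H^1(Y_{\text{pro\'et}},\hat\cO^+(1))\ra H^0(Y,\Omega^1),$$
which sends the Kummer class $[u]$ of a unit to $du/u$. For $Y=X^\an$, its $\bC$-linear extension is
the edge map of the Hodge--Tate spectral sequence (\cite{S2}, Theorem~3.20). This edge map is onto,
because $H^2(X,\cO)=0$.

For a closed disc $D$, the image of $\mathrm{HT}$ is bounded. Indeed, norms can be computed on the
circle $|t|=1$, where this follows from the computation of the cohomology of $\hat\cO^+$ in
Lemmas~5.5 and 5.6 of \cite{S1}. Since $\xi|_D-[u_j]$ is divisible by $p^j$, we get
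$\mathrm{HT}(\xi)|_D=\lim du_j/u_j=\om_\xi$.
\end{proof}

\section{Curves with trivial outer monodromy}\label{inert}

Fix an {\it isometric} automorphism $\sg$ of the field $\bC$. It is the identity on $\Q_p$. Let $X$
be a smooth connected curve over $\bC$ with a $\sg$-semilinear automorphism $\sg_X$. This acts on
points and on rational functions in such a way that $(\sg_Xf)(\sg_Xx)=\sg(f(x))$. Since $\sg$ is
isometric, $\sg_X$ induces a homeomorphism of $X^\an$, and the construction $\xi\mapsto\om_\xi$
commutes with it.

\begin{definition}
The curve $X$ is {\it inert} if it is hyperbolic and $\sg_X$ induces the trivial outer automorphism of
the \'etale fundamental group $\pi_1(X)$.
\end{definition}

Equivalently, $\sg_X$ has a lift $\tilde\sg$ to the universal pro-\'etale covering $\tilde X$ which
commutes with $\pi_1(X)$. This lift is unique, because $\pi_1(X)$ has trivial center. Every connected
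finite \'etale covering $Y\ra X$ then carries a canonical lift $\sg_Y$, for which $Y$ is inert. These
lifts commute with all morphisms of coverings.

Suppose that $X$ is inert and open in a hyperbolic curve $X'$ to which $\sg_X$ extends. For a
covering $Y'\ra X'$, the canonical lift on $Y'|_X$ extends to $Y'$. Hence $X'$ is inert, and the
canonical lifts for $X$ and $X'$ agree.

If $X$ is proper and inert, then $\sg_X$ acts trivially on $H^1(X,\Z/m)$, and so, by cup product, on
$H^2(X,\Z/m)\cong\mathrm{Hom}(\mu_m,\Z/m)$. Thus $\sg$ fixes all roots of unity. It follows that
$\sg_X$ fixes every class $\xi\in H^1(X,\Z_p(1))$, and hence every form $\om_\xi$.

For a proper curve $Z$ of genus at least $2$, the dual graph of the stable reduction embeds in $Z^\an$
as a metric graph $\Sigma(Z)$, the {\it skeleton}. Its complement is a disjoint union of open discs
(cf. \cite{BPR}).

\begin{lemma}\label{skeleton}
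If $Z$ is proper and inert, then $\sg_Z$ fixes $\Sigma(Z)$ pointwise.
\end{lemma}

\begin{proof}
By uniqueness of the stable model, $\sg_Z$ acts on its special fiber $Z_0$, and it acts on
$\Sigma(Z)$ by an isometric automorphism of graphs. Let $\ell\neq p$ be an odd prime. The group
$H^1(Z_0,\Z/\ell)$ embeds in $H^1(Z,\Z/\ell)$, so $\sg_Z$ acts trivially on it. Consider the exact
sequence
$$0\ra H^1(\Sigma(Z),\Z/\ell)\ra H^1(Z_0,\Z/\ell)\ra\bigoplus_v H^1(Z_v,\Z/\ell)\ra 0,$$
where $Z_v$ is the normalized component corresponding to the vertex $v$. It shows that $\sg_Z$ fixes
every vertex of genus $g_v>0$ and acts trivially on $H^1(\Sigma(Z),\Z/\ell)$. The action on
$H^1(\Sigma(Z),\Z)$ has finite order and $\ell\geq 3$, so this action is trivial too.

Attach $g_v$ loops at each vertex $v$, and extend the action by the identity on them. We get an
automorphism, trivial on homology, of a finite connected graph whose vertices have valence at least
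$3$. Such an automorphism is the identity.
\end{proof}

\begin{lemma}\label{zeros}
Let $Y$ be an inert curve whose compactification $\ol Y$ has genus at least $2$, and let
$\xi\in H^1(Y,\Z_p(1))$. Then every isolated zero $y\in Y(\bC)$ of $\om_\xi$ is fixed by $\sg_Y$.
\end{lemma}

\begin{proof}
Suppose that $\sg_Yy\neq y$. Choose a closed disc $D\subset Y^\an$ around $y$ which is disjoint from
$\sg_YD$. By Lemma~\ref{disc}, there are a connected \'etale Galois covering $Z\ra Y$ and a connected
component $U$ of the inverse image of $D$ which is not a closed disc.

The set $U$ is disjoint from $\sg_ZU$. By Lemma~\ref{skeleton}, it does not meet $\Sigma(\ol Z)$.
So it lies in an open disc $B$ which is a component of $\ol Z^\an\ssm\Sigma(\ol Z)$. The Galois group
permutes these components. Let $H$ be the stabilizer of $B$. The image of $B$ in $\ol Y^\an$ is
$B/H$. This is again an open disc: if $s$ is a coordinate on $B$, then $t=\prod_{h\in H}h^*s$ is a
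coordinate on $B/H$. It contains $D$, because $U$ maps onto $D$.

A connected affinoid domain in an open disc is obtained from a closed subdisc by removing finitely
many open discs. For $D$, none is removed, since the units on $D$ have constant absolute value. Thus
$D=\{|t-a|\leq r\}$ for some $a$ and $r$, and $U$ is a connected component of the subset of $B$
defined by the same inequality. By the maximum principle, this inequality holds on the smallest
closed disc in $B$ containing $U$. Hence $U$ equals that disc, a contradiction.
\end{proof}

The next lemma allows us to introduce new punctures. It rests on a theorem of Hoshi and Mochizuki.
For a hyperbolic curve $X$ over $\bC$, let $X_2$ be the complement of the diagonal in $X\times X$.
The first projection gives an exact sequence
$$1\ra\pi_1(X\ssm\{x\})\ra\pi_1(X_2)\ra\pi_1(X)\ra 1.$$
An automorphism of $\pi_1(X_2)$ is {\it FC-admissible} if it preserves the kernel of each of the two
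projections and permutes the conjugacy classes of cuspidal inertia subgroups in each of the two outer
terms above. Theorem~B of \cite{HM} implies that an FC-admissible automorphism which is inner on
$\pi_1(X)$ is inner.

\begin{lemma}\label{puncture}
Let $X$ be inert and $x\in X(\bC)$. Suppose that, for every connected finite \'etale covering
$Y\ra X$, the automorphism $\sg_Y$ fixes all points over $x$. Then $X\ssm\{x\}$ is inert.
\end{lemma}

\begin{proof}
The semilinear automorphism $\sg_2$ of $X_2$ induced by $\sg_X$ commutes with both projections and
preserves the boundary. So it acts on $\pi_1(X_2)$ by an FC-admissible outer automorphism, which is
trivial by the theorem just quoted. Let $\tilde\sg_2$ be a lift of $\sg_2$ to the universal covering
$\tilde X_2$ which commutes with $\pi_1(X_2)$. On the quotient $X_2\times_X\tilde X$, it induces a lift
commuting with $\pi_1(X)$. Since this group has trivial center, that lift is $\sg_2\times\tilde\sg$.

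By hypothesis, $\tilde\sg$ fixes a point $\tilde x$ over $x$. Therefore $\tilde\sg_2$ preserves the
fiber of $\tilde X_2\ra\tilde X$ over $\tilde x$. This fiber is the universal covering of
$X\ssm\{x\}$, and $\tilde\sg_2$ commutes with its Galois group.
\end{proof}

Two points which can be removed separately need not be removable together. The following definition
takes care of this.

\begin{definition}
Let $X$ be proper and inert. A finite set $S\subset X(\bC)$ is {\it removable} if $\sg_XS=S$ and
$X\ssm S$ is inert. A point $x\in X(\bC)$ is {\it anchored} if, for every removable set $S$ not
containing $x$ and every connected finite \'etale covering $Y\ra X\ssm S$, the automorphism $\sg_Y$
fixes all points over $x$. The set of anchored points is denoted by $A$.
\end{definition}

\begin{proposition}\label{anchored}
Let $X$ be proper and inert.
\begin{enumerate}
\item The set $A$ is closed in $X(\bC)$, for the topology defined by the absolute value, and it is
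fixed pointwise by $\sg_X$.
\item If $S_0\subset A$ is finite and $\xi\in H^1(X\ssm S_0,\Z_p(1))$, then every isolated zero of
$\om_\xi$ in $X\ssm S_0$ belongs to $A$.
\end{enumerate}
\end{proposition}

\begin{proof}
For each $S$ and $Y$ as in the definition, the points moved by $\sg_Y$ form an open subset of
$Y(\bC)$, whose image in $X(\bC)$ is open. The complement of $A$ is the union of these images. Taking
$S=\emptyset$ and $Y=X$ shows that $\sg_X$ fixes $A$ pointwise. This proves the first item.

Let $x$ be an isolated zero of $\om_\xi$. Let $S$ be a removable set not containing $x$, and let
$Y\ra X\ssm S$ be a connected finite \'etale covering. By Lemma~\ref{puncture}, the union of a
removable set and an anchored point is removable. By induction, $S\cup S_0$ is removable. Let $Y'$ be
the part of $Y$ over $X\ssm(S\cup S_0)$. The points over $x$ are isolated zeros of the form attached
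to the pull-back of $\xi$ to $Y'$. By Lemma~\ref{zeros}, they are fixed by $\sg_{Y'}$, which is the
restriction of $\sg_Y$.
\end{proof}

\section{Faithfulness of decomposition groups}\label{faithfulness}

Proposition~\ref{anchored} can be iterated: zeros of differentials give new punctures, new punctures
give new units, and new units give new differentials. We show that this process generates a
differential field, and that the curve is defined over its field of constants. Hodge--Tate
differentials were used to recover a curve from its fundamental group by Mochizuki \cite{M1}.
Approximation by logarithmic differentials appears in \cite{Lep}.

\begin{theorem}\label{descent}
Let $\sg$ be an isometric automorphism of $\bC$, and let $X$ be a curve which is inert for $\sg$.
Then $X$ has a model over an algebraically closed subfield $k\subset\bC$ on which $\sg$ is the
identity.
\end{theorem}

\begin{proof}
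We first reduce to the proper case. Choose a connected \'etale Galois covering $Y\ra X$ such that
$\ol Y\ra\ol X$ ramifies over every puncture and $\ol Y$ has genus at least $2$. The curve $\ol Y$ is
inert. If it has a model over an algebraically closed field $k$, then its automorphisms are defined
over $k$. So are the quotient $\ol X$ and the branch locus, which is $\ol X\ssm X$.

Assume then that $X$ is proper, and let $A$ be its set of anchored points.

\medskip\noindent{\it Step 1. A vector space of differentials with divisors in $A$.}
Call a closed disc $D\subset X^\an$ {\it free} if it contains no point of $A$. Since $A$ is closed,
every point of $X(\bC)\ssm A$ lies in a free disc. For a free disc $D$, the forms
$$p^{-m}\om_\xi|_D,\qquad m\geq 0,\quad S\subset A\text{ finite},\quad\xi\in H^1(X\ssm S,\Z_p(1)),$$
constitute a $\Q_p$-vector space. Let $W(D)$ be its closure in $\Omega^1(D)$.

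By Proposition~\ref{anchored}, each of the displayed forms is either zero or nowhere vanishing on
$D$. The same is true of the elements of $W(D)$. Indeed, if $h\in\cO(D)$ is a non-zero limit of
units, then $\|h-u\|<\|u\|$ for some unit $u$, and so $h$ is a unit.

Let $\cG$ be the $\Q_p$-vector space of rational differentials on $X$ whose poles lie in $A$ and whose
restriction to every free disc $D$ belongs to $W(D)$. By the above, the divisor of a non-zero element
of $\cG$ is supported in $A$. By Theorem~\ref{HT}, the space $\cG$ contains $\om_\xi$ for all
$\xi\in H^1(X,\Z_p(1))$, and one of these forms is non-zero. Fix such a form $\eta$, and put
$$V:=\{f\in\bC(X)\mid f\eta\in\cG\}.$$
This is a $\Q_p$-vector space containing $1$. The divisor of each of its non-zero elements is
supported in $A$.

\medskip\noindent{\it Step 2. For every $h$ in the ring $\Q_p[V]$, we have $dh\in\cG$.}
Let $f\in V$, and let $D$ be a free disc. For $a\in\Q_p$ with $\|af\|<1$ on $D$, the function $1+af$
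is a non-zero element of $V$. So it is a unit on $X\ssm S$ for a finite set $S\subset A$. Its Kummer
class shows that
$$\frac{d(1+af)}{1+af}=\sum_{m\geq 1}(-1)^{m-1}a^mf^{m-1}df\ \in\ W(D).$$
Dividing by $a$ and letting $a$ tend to $0$, we get $df\in W(D)$. If the first $m-1$ coefficients of
the series lie in $W(D)$, we subtract the corresponding terms, divide by $a^m$ and pass to the limit
again. Thus $f^{m-1}df\in W(D)$ for all $m\geq 1$, and so $d(f^m)\in\cG$. By polarization, the powers
of elements of $V$ span $\Q_p[V]$ over $\Q_p$. This proves the claim.

There are two consequences. First, the derivation $\partial f:=df/\eta$ of $\bC(X)$ maps $\Q_p[V]$
into $V$. Hence it preserves the field $\Q_p(V)$. Second, let $h\in\Q_p[V]$ be non-constant. Its poles
lie in $A$. Its zeros are zeros of the non-zero element $d(h^2)$ of $\cG$, so they lie in $A$ as well.
Therefore:
\begin{equation}\label{divisors}
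\text{the divisor of every non-zero element of }\Q_p(V)\text{ is supported in }A.
\end{equation}

\noindent{\it Step 3. The field of definition.}
Let $E$ be the field of $\sg_X$-invariant elements of $\Q_p(V)$. The forms $\om_\xi$, for
$\xi\in H^1(X,\Z_p(1))$, are invariant. Hence $E$ contains all the ratios $\om_\xi/\eta$ and is stable
under $\partial$. Its field of constants is $k_0:=E\cap\bC$.

In a differential field of characteristic $0$, finitely many elements are linearly dependent over the
constants if and only if their Wronskian vanishes (cf. \cite{Kol}, Ch.~II, \S 1). Applying this in
$E$ and in $\bC(X)$, we see that $E$ and $\bC$ are linearly disjoint over $k_0$.

By Theorem~\ref{HT}, the compositum $E\bC$ contains all ratios of regular differentials. If $X$ is not
hyperelliptic, these generate $\bC(X)$. If $X$ is hyperelliptic, they generate the subfield fixed by
the hyperelliptic involution. For a non-constant $f$ in this subfield, the non-zero function
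$\partial f\in E\bC$ is anti-invariant. So $E\bC=\bC(X)$ in both cases.

Let $k$ be the algebraic closure of $k_0$ in $\bC$. The fields $Ek$ and $\bC$ are linearly disjoint
over $k$ and generate $\bC(X)$. Hence $Ek$ is the function field of a model of $X$ over $k$.

\medskip\noindent{\it Step 4. The automorphism $\sg$ is the identity on $k$.}
Let $a\in k$, with minimal polynomial $R$ over $k_0$. Choose a non-constant $h\in E$ and a point
$x\in X(\bC)$ with $h(x)=a$. Then $x$ is a zero of the non-zero function $R(h)\in E$. By
(\ref{divisors}), it is anchored, so $\sg_Xx=x$. Since $h$ is invariant,
$$\sg(a)=(\sg_Xh)(\sg_Xx)=h(x)=a.\qedhere$$
\end{proof}

Let $X$ be a hyperbolic curve over a field $F$ of characteristic $0$, and let
$$\rho_X\colon G_F\ra\out(\pi_1(X_{\ol F}))$$
be its outer Galois representation. The kernel of $\rho_X$ fixes all algebraic numbers. This is due to
Bely\u\i\ \cite{Belyi} for the line minus three points, to Matsumoto \cite{Mat} for affine curves and to
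Hoshi and Mochizuki (\cite{HM}, Theorem~C) in general. On decomposition groups, Theorem~\ref{descent}
extends this to the transcendental parameters of the curve. By the {\it field of moduli} of $X$ we mean
the residue field of the corresponding point of the coarse moduli scheme over $\Q$, the punctures
being unordered.

\begin{theorem}\label{faithful}
Let $X$ be a hyperbolic curve over $F$. Fix an absolute value on $\ol F$ extending the $p$-adic one on
$\Q$, and let $\Delta\subset G_F$ be its decomposition group. Then $\Delta\cap\ker\rho_X$ fixes every
element of $\ol F$ which is algebraic over the field of moduli of $X$. In particular, if $F$ is
algebraic over the field of moduli, then $\rho_X$ is faithful on $\Delta$.
\end{theorem}

\begin{proof}
An element $\sg\in\Delta\cap\ker\rho_X$ extends to an isometric automorphism of the completion $\bC$ of
$\ol F$, and $X_\bC$ is inert for it. The field $k$ of Theorem~\ref{descent} contains the field of
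moduli and is algebraically closed.
\end{proof}

The theorem applies, for instance, to the generic curve of type $(g,n)$ and to every $p$-adic absolute
value on the function field of the moduli space.

A curve satisfies {\it resolution of nonsingularities} if every point of type $2$ of its Berkovich
space comes from a component of the stable reduction of some finite \'etale covering. The notion
originates with Tamagawa \cite{Tam}. It was established by Lepage \cite{Lep} for Mumford curves, and by
Mochizuki and Tsujimura \cite{MT} for all hyperbolic curves over $p$-adic local fields. The next
corollary includes all hyperbolic curves over $\Cp$, as well as generic curves.

\begin{corollary}\label{RNS}
Let $X$ be a hyperbolic curve over $\bC$, and suppose that the algebraic closure of its field of moduli
is dense in $\bC$. Then, for every $x\in X^\an$, the natural homomorphism $G_{\cH(x)}\ra\pi_1(X)$ is
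injective. In particular, $X$ satisfies resolution of nonsingularities.
\end{corollary}

\begin{proof}
We may assume that $x\notin X(\bC)$. Let $X_0$ be a model of $X$ over the algebraic closure $k_1$ of
its field of moduli. Let $\sg$ be in the kernel, and extend it to the completed algebraic closure
$\bC'$ of $\cH(x)$. The curve $X'=X\otimes\bC'$, with the automorphism $1\otimes\sg$, is inert. On
every covering, the canonical lift is again $1\otimes\sg$.

Let $x'\in X'(\bC')$ be the tautological point. The assumption on $\sg$ says that $x'$ satisfies the
hypothesis of Lemma~\ref{puncture}. By Theorem~\ref{descent}, the curve $X'\ssm\{x'\}$ has a model over
an algebraically closed field $k$ fixed by $\sg$. Then $k_1\subset k$, and $x'\in X_0(k)$, because
$X_0$ has a finite automorphism group. So $k$ contains the algebraic closure of $k_1(X_0)$, which is
dense in $\bC'$. Hence $\sg=1$.

It follows that every finite extension of $\cH(x)$ is contained in $\cH(y)$, for some point $y$ over
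$x$ in a finite \'etale covering. If $x$ has type $2$, choose an extension whose residue field is a
function field of positive genus. Then $y$ has positive genus, so it corresponds to a component of the
stable reduction.
\end{proof}

\section{Decomposition groups and the D--M boundary}\label{boundary}

The profinite group $\hGG$ acts continuously on the compact Hausdorff space
$\hat N_p:=\varprojlim_\ld N^\ld_p$, where the limit is over all levels, and
$N^\ld_p=\hat N_p/\hGG^\ld$. Theorem~\ref{faithful} controls the stabilizers of the points which lie
over smooth curves. In order to use compactness, we must also treat the points of the boundary.

\begin{theorem}\label{free}
The congruence kernel $\cC$ acts freely on $\hat N_p$.
\end{theorem}

\begin{proof}
A point of $\hat N_p$ is a point $\tilde x$ of the scheme $\varprojlim_\ld\ccM^\ld\otimes\Cp$, together
with an absolute value on its residue field $\tilde\kappa$. Suppose that it is fixed by
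$c\in\cC\subset\hGG^\mu$. Let $x$ be the image of $\tilde x$ in $\ccM^\mu\otimes\Cp$, with residue field
$\kappa$. Then $c$ induces an isometric automorphism of the Galois extension $\tilde\kappa/\kappa$. It is
enough to show that this automorphism is trivial. In that case $c$ lies in the inertia group of
$\tilde x$, and $c=1$ by (L2).

Extend the absolute value to an algebraic closure $\ol\kappa$ of $\tilde\kappa$. All such extensions
are conjugate over $\tilde\kappa$. Hence the automorphism induced by $c$ extends to an isometric
element $\sg\in G_\kappa$, and then to the completion $\bC$ of $\ol\kappa$.

Let $U$ be the complement of the boundary in the henselization of $\ccM^\mu\otimes\Cp$ at $x$. By
Abhyankar's lemma, there is an exact sequence
$$1\ra\hat\Z^r\ra\pi_1(U)\ra G_\kappa\ra 1,$$
where $r\geq 0$ is the number of nodes of the stable pointed curve $X_0$ over $\ol\kappa$ defined by
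$x$. For a suitable base point, $\pi_1(U)$ maps onto the stabilizer of $\tilde x$ in $\hGG^\mu$, and
$\hat\Z^r$ maps onto the inertia group. So there is an element $\gamma\in\pi_1(U)$ which maps both to
$\sg$ and to $c$.

Let $X_1,\dots,X_s$ be the connected components of the complement of the nodes and the marked points in
$X_0$. They are hyperbolic curves, of types $(g_i,n_i)$. Specialization identifies $\hat\Pi$ with the
admissible fundamental group of $X_0$, in which the groups $\pi_1(X_i)$ are embedded up to conjugacy.
The outer action of $\gamma$ carries $\pi_1(X_i)$ to $\pi_1(\sg X_i)$ by the outer isomorphism induced
by $\sg$. The subgroups $\pi_1(X_i)$ are pairwise non-conjugate, and each is its own normalizer
(\cite{M2}, Proposition~1.2). Now $\gamma$ acts on $\hat\Pi$ by an inner automorphism, because
$c\in\cC$. It follows that $\sg$ preserves each $X_i$ and acts on $\pi_1(X_i)$ by an inner
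automorphism. By Theorem~\ref{descent}, each $X_i\otimes\bC$ has a model over an algebraically closed
subfield $k_i$ of the fixed field $\bC^\sg$.

Let $\GG^\ld$ be any level, and let $y\in\ccM^\ld(\bC)$ be the point given by $\tilde x$. Order the
punctures of the curves $X_i$, so that they define a $\bC$-point of $P=\prod_i\cM_{g_i,n_i}$. By (L3),
the point $y$ comes from a point over it in a connected finite \'etale covering of $P$, defined over
$\ol\Q$. By the K\"unneth formula for fundamental groups, this covering is dominated by a product
$\prod_iM_i$, where $M_i$ is a $\ol\Q$-variety, finite \'etale over $\cM_{g_i,n_i}$. Thus $y$ is the
image, under a morphism defined over $\ol\Q$, of a point $(y_1,\dots,y_s)$, where $y_i\in M_i(\bC)$
lies over $X_i$. Since $M_i$ is finite over the coarse moduli space, $y_i\in M_i(k_i)$. Therefore $y$
is rational over $\bC^\sg$.

The field $\tilde\kappa$ is generated over $\Cp$ by the coordinates of these points $y$, as $\ld$
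varies. So $\sg$ is the identity on $\tilde\kappa$.
\end{proof}

\section{The congruence subgroup problem}\label{congruence}

The congruence subgroup property for $\GG$ was conjectured by Ivanov \cite{Iv}. It holds in genus $0$
by Diaz, Donagi and Harbater \cite{DDH}, in genus $1$ by Asada \cite{Asada} and in genus $2$ by Boggi
\cite{Hyp}. It is open in every higher genus (cf. Question~9.6 in \cite{DGS}).

The approach of \S 7 in \cite{B} is through the nerves of the D--M boundaries of the geometric level
structures. For a closed surface, it identifies $\cC$ with the fundamental group of their inverse limit,
{\it provided} that the congruence subgroup property holds in all smaller genera (see also Kent
\cite{Kent}). With $p$-adic nerves in place of the nerves of the boundary, no hypothesis is needed.

For a level $\GG^\ld$ and a geometric level $\GG^K$, we write $\ccM^{\ld\cap K}$ for the level
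structure associated to $\GG^\ld\cap\GG^K$. The congruence subgroup property says that
$\ccM^{\ld\cap K}\ra\ccM^K$ is an isomorphism for some $K$.

\begin{theorem}\label{main}
Let $2g-2+n>0$. For every level $\GG^\ld$ and every prime $p$, there is a geometric level $\GG^K$ such
that the covering $\ccM^{\ld\cap K}\ra\ccM^K$ is locally trivial over $\Cp$. In particular,
$N_p^{\ld\cap K}\ra N_p^K$ is a covering of topological spaces, with group
$\GG^K/(\GG^\ld\cap\GG^K)$.
\end{theorem}

\begin{proof}
Let $\Phi\subset\hGG$ be the set of elements which have a fixed point in $\hat N_p$. It is the
projection of a closed subset of $\hGG\times\hat N_p$, hence compact. By Theorem~\ref{free}, the compact
set $\Phi\ssm\hGG^\ld$ does not meet $\cC=\bigcap_K\hGG^K$. The closed subgroups $\hGG^K$ form a
filtered family, so one of them satisfies
$$\Phi\cap\hGG^K\subset\hGG^\ld.$$
Suppose that $f\in\hGG^K$ fixes a point of $N_p^{\ld\cap K}=\hat N_p/(\hGG^\ld\cap\hGG^K)$. Then
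$hf\in\Phi$ for some $h\in\hGG^\ld\cap\hGG^K$. Hence $hf$, and so $f$, belongs to $\hGG^\ld$. This shows
that the Galois group of the covering acts freely on $N_p^{\ld\cap K}$. We conclude by
Remark~\ref{quotient}.
\end{proof}

Choose a compatible system of $\Cp$-points of the varieties $\cM^\ld$ as base points. Let
$\hat\pi_1(N^K_p)$ be the profinite completion of the topological fundamental group of $N_p^K$.

\begin{theorem}\label{kernel}
For $2g-2+n>0$ and every prime $p$, there is a natural isomorphism
$$\cC\cong\varprojlim_K\hat\pi_1(N^K_p).$$
In particular, the right hand side does not depend on $p$, and the congruence subgroup property holds
if and only if it is trivial for one prime.
\end{theorem}

\begin{proof}
A connected finite topological covering of $N^K_p$ has a unique structure of analytic space for which
the projection is a local isomorphism. The projection is then finite \'etale, hence algebraic by GAGA.
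Since $\ccM^K$ is normal, the covering remains connected over $\cM^K$. We thus obtain a compatible system
of epimorphisms $\hGG^K\ra\hat\pi_1(N^K_p)$. Its limit is an epimorphism
$\cC\ra\varprojlim_K\hat\pi_1(N^K_p)$.

Let $c\in\cC$ be non-trivial. Choose a level with $c\notin\hGG^\ld$, and then $K$ as in
Theorem~\ref{main}. The homomorphism $\hGG^K\ra\GG^K/(\GG^\ld\cap\GG^K)$ does not kill $c$, and it factors
through $\hat\pi_1(N^K_p)$. So the limit map is injective.
\end{proof}

Theorem~\ref{main} has a consequence which can be stated in terms of rational points alone. A curve
over a $p$-adic field which has a sufficiently fine geometric level structure automatically has the
given level structure, and the required geometric level does not depend on the curve or on the degree
of the field.

\begin{corollary}\label{points}
For every level $\GG^\ld$ and every prime $p$, there are a geometric level $\GG^K$ and a model of the
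covering $\ccM^{\ld\cap K}\ra\ccM^K$ over a finite extension $F_0$ of $\Q_p$ with the following
property. For every complete extension $F$ of $F_0$, the map $\ccM^{\ld\cap K}(F)\ra\ccM^K(F)$ is
surjective.
\end{corollary}

\begin{proof}
Take $K$ as in Theorem~\ref{main}, and let $Q$ be the Galois group of the covering. Choose a finite
extension $F_1$ of $\Q_p$ over which the covering and the action of $Q$ are defined. The group
$G_{F_1}\times Q$ acts continuously on $N_p^{\ld\cap K}$. The elements which have a fixed point form a
closed set, which meets $\{1\}\times Q$ only in the identity. So there is a finite extension $F_0$ of
$F_1$ such that no element $(\tau,q)$, with $\tau\in G_{F_0}$ and $q\neq 1$, has a fixed point.

Then $Q$ acts freely on $N_p^{\ld\cap K}/G_{F_0}$, which is the Berkovich space of the model over $F_0$
(\cite{Ber1}, \S 1.3). By Remark~\ref{quotient}, the covering is locally trivial over $F_0$. Hence every
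$F$-point lifts.
\end{proof}

\begin{remark}
The same statement with $F_0$ a number field, and $F$ ranging over its finite extensions, is
equivalent to the congruence subgroup property. Indeed, by Hilbert's irreducibility theorem, it forces
the covering to have degree one. In this sense, Corollary~\ref{points} is the local form of the
conjecture.
\end{remark}

Theorem~\ref{faithful} also gives information in higher degrees: in the tower of geometric levels,
\'etale cohomology with compact supports is purely topological. Let $\dot N_p^K\subset N_p^K$ be the open
subset lying over $\cM^K$.

\begin{proposition}\label{cohomology}
For every finite abelian group $\Lambda$, every prime $p$ and every $i\geq 0$, the natural map
$$\varinjlim_K H^i_c(\dot N^K_p,\Lambda)\ra\varinjlim_K H^i_{c,\text{\rm\'et}}(\cM^K,\Lambda)$$
is an isomorphism.
\end{proposition}

\begin{proof}
Let $M=(\cM^\mu\otimes\Cp)^\an$, and let $\pi$ be the projection of its \'etale site to the underlying
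space $\dot N_p^\mu$. Let $\mathcal F_K$ be the direct image on $M$ of the constant \'etale sheaf
$\Lambda$ on $\cM^K$. By \S 5.2 and Theorem~7.1.1 of \cite{Ber2}, there is a spectral sequence
$$H^a_c(\dot N^\mu_p,R^b\pi_*\mathcal F_K)\Rightarrow H^{a+b}_{c,\text{\'et}}(\cM^K,\Lambda),$$
whose row $b=0$ is $H^a_c(\dot N^K_p,\Lambda)$. The stalk of $R^b\pi_*\mathcal F_K$ at a point $v$ is the
cohomology of $G_{\cH(v)}$ with coefficients in the module of maps $\GG^\mu/\GG^K\ra\Lambda$
(\cite{Ber2}, Proposition~4.2.4).

The field $\cH(v)$ is the completion of a residue field of the $\ol\Q$-scheme $\cM^\mu$. That residue
field is algebraic over the field of moduli of the corresponding curve. By Theorem~\ref{faithful}, the
group $G_{\cH(v)}$ embeds in $\hGG^\mu/\cC$. The direct limit of the coefficient modules is the module
of continuous maps $\hGG^\mu/\cC\ra\Lambda$, which is acyclic for every closed subgroup. Hence
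$\varinjlim_KR^b\pi_*\mathcal F_K=0$ for $b>0$. Since cohomology with compact supports commutes with
filtered direct limits, the proposition follows.
\end{proof}

These results stop short of the congruence subgroup property. Lemma~\ref{zeros} applies only to
automorphisms which preserve a $p$-adic absolute value, and we have no method for showing that an
element of $\cC$ preserves one. Accordingly, the level $\GG^K$ in Theorem~\ref{main} depends on $p$,
although, by intersecting levels, it can be chosen to work for any finite set of primes.

\begin{question}
For a given level $\GG^\ld$, is there a geometric level $\GG^K$ which satisfies the conclusion of
Theorem~\ref{main} for infinitely many primes?
\end{question}

This is exactly what remains to be proved. Suppose that such a $K$ exists, and choose a level
$\GG^\nu\leq\GG^K$ as in (L1). At one of those primes, the smooth projective variety $\ccM^\nu$ has good
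reduction, so $N^\nu_p$ is contractible. The pull-back of the covering to $\ccM^\nu$ is locally trivial,
hence trivial. Then $\GG^\ld$ contains $\GG^\nu$, and so it contains a geometric level.

\begin{thebibliography}{99}

\bibitem{Asada} M. Asada. {\it The faithfulness of the monodromy representations associated with
certain families of algebraic curves}. J. Pure Appl. Algebra {\bf 159} (2001).

\bibitem{BPR} M. Baker, S. Payne, J. Rabinoff. {\it On the structure of non-Archimedean analytic
curves}. Contemp. Math. {\bf 605} (2013).

\bibitem{Belyi} G. V. Bely\u\i. {\it On Galois extensions of a maximal cyclotomic field}. Math.
USSR-Izv. {\bf 14} (1980).

\bibitem{Ber1} V. G. Berkovich. {\it Spectral theory and analytic geometry over non-Archimedean
fields}. Math. Surveys Monogr. {\bf 33}, Amer. Math. Soc. (1990).

\bibitem{Ber2} V. G. Berkovich. {\it \'Etale cohomology for non-Archimedean analytic spaces}. Publ.
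Math. IH\'ES {\bf 78} (1993).

\bibitem{Ber3} V. G. Berkovich. {\it Smooth $p$-adic analytic spaces are locally contractible}. Invent.
Math. {\bf 137} (1999).

\bibitem{Hyp} M. Boggi. {\it The congruence subgroup property for the hyperelliptic modular group: the
open surface case}. Hiroshima Math. J. {\bf 39} (2009).

\bibitem{B} M. Boggi. {\it Galois coverings of moduli spaces of curves and loci of curves with
symmetry}. arXiv:1111.2372.

\bibitem{Col} R. Coleman. {\it Hodge--Tate periods and $p$-adic abelian integrals}. Invent. Math.
{\bf 78} (1984).

\bibitem{DGS} R. Detcherry, P. Godfard, R. Santharoubane. {\it On the density and surjectivity of
$\mathrm{SO}(3)$-Witten--Reshetikhin--Turaev quantum representations}. arXiv:2607.09633.

\bibitem{DDH} S. Diaz, R. Donagi, D. Harbater. {\it Every curve is a Hurwitz space}. Duke Math. J.
{\bf 59} (1989).

\bibitem{HM} Y. Hoshi, S. Mochizuki. {\it On the combinatorial anabelian geometry of nodally
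nondegenerate outer representations}. Hiroshima Math. J. {\bf 41} (2011).

\bibitem{HL} E. Hrushovski, F. Loeser. {\it Non-archimedean tame topology and stably dominated types}.
Ann. of Math. Studies {\bf 192} (2016).

\bibitem{Iv} N. V. Ivanov. {\it Fifteen problems about the mapping class groups}. Proc. Sympos. Pure
Math. {\bf 74} (2006).

\bibitem{Kent} A. Kent. {\it Congruence kernels around affine curves}. J. Reine Angew. Math. {\bf 713}
(2016); arXiv:1109.1267.

\bibitem{Kol} E. R. Kolchin. {\it Differential algebra and algebraic groups}. Academic Press (1973).

\bibitem{Lep} E. Lepage. {\it Resolution of nonsingularities for Mumford curves}. Publ. Res. Inst. Math.
Sci. {\bf 49} (2013); arXiv:1111.5342.

\bibitem{Mat} M. Matsumoto. {\it Galois representations on profinite braid groups on curves}. J. Reine
Angew. Math. {\bf 474} (1996).

\bibitem{M1} S. Mochizuki. {\it The local pro-$p$ anabelian geometry of curves}. Invent. Math. {\bf 138}
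(1999).

\bibitem{M2} S. Mochizuki. {\it A combinatorial version of the Grothendieck conjecture}. Tohoku Math. J.
{\bf 59} (2007).

\bibitem{MT} S. Mochizuki, S. Tsujimura. {\it Resolution of nonsingularities, point-theoreticity, and
metric-admissibility for $p$-adic hyperbolic curves}. RIMS preprint, version of March 2024.

\bibitem{S1} P. Scholze. {\it $p$-adic Hodge theory for rigid-analytic varieties}. Forum Math. Pi
{\bf 1} (2013).

\bibitem{S2} P. Scholze. {\it Perfectoid spaces: a survey}. Current Developments in Mathematics 2012,
Int. Press (2013).

\bibitem{Tam} A. Tamagawa. {\it Resolution of nonsingularities of families of curves}. Publ. Res. Inst.
Math. Sci. {\bf 40} (2004).

\bibitem{Tate} J. Tate. {\it $p$-divisible groups}. Proc. Conf. Local Fields (Driebergen, 1966),
Springer (1967).

\end{thebibliography}

\end{document}
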